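\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{cor}[dfn]{Corollary}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{ex}[dfn]{Example}
\newtheorem{quest}[dfn]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Voronoi partitions and multilinear restriction]
{Applications of Voronoi partitions to the endpoint multilinear restriction conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using convex Voronoi partitions with prescribed volumes, we prove
\begin{enumerate}
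\item the endpoint multilinear restriction conjecture of Bennett, Carbery and Tao for convex $C^2$ hypersurfaces, including the paraboloid, the sphere and the cone; and
\item a vector-valued version, in which each component has its own hypersurface.
\end{enumerate}
Both hold in every dimension and have no logarithmic loss.
\end{abstract}

\maketitle

\section{Introduction and the statement of main results}

Let $\Sigma_1,\dots,\Sigma_n$ be compact pieces of $C^2$ hypersurfaces in $\R^n$, $n\geq2$. They are called \emph{transversal} if $n$ unit normals, one from each $\Sigma_j$, are always linearly independent. With $\sigma$ the surface measure, we set
\[
E_jg(x):=\int_{\Sigma_j}e^{ix\cdot\xi}g(\xi)\,d\sigma(\xi).
\]
Bennett, Carbery and Tao \cite{bct} conjectured that transversality implies
\begin{align}\label{conj}
\Big\|\prod_{j=1}^nE_jg_j\Big\|_{L^{2/(n-1)}(\R^n)}\leq C\prod_{j=1}^n\|g_j\|_{L^2(\Sigma_j)}.
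\end{align}
For $n=2$ this is classical. For $n\geq3$ there are two basic results.
\begin{enumerate}
\item (Local estimate, \cite{bct}) On a ball of radius $R\geq1$, the inequality (\ref{conj}) holds with $C=C_\varepsilon R^\varepsilon$ for every $\varepsilon>0$.
\item (Endpoint Kakeya estimate, \cite{guth}) The inequality for tubes that would follow from (\ref{conj}) is true. Guth obtained it by the polynomial ham sandwich method.
\end{enumerate}
The next two examples explain the form of (\ref{conj}).

\begin{ex}\upshape
If the $\Sigma_j$ lie in the coordinate hyperplanes, then Plancherel's theorem reduces (\ref{conj}) to the Loomis--Whitney inequality.
\end{ex}

\begin{ex}\upshape
Let $g_j$ be the indicator function of a disc of radius $1/R$ in $\Sigma_j$. Then $|E_jg_j|$ is of order $R^{1-n}$ on a ball of radius $cR$. Hence $2/(n-1)$ cannot be replaced by a smaller exponent, whatever the curvature is.
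\end{ex}

We call a hypersurface \emph{convex} if, near each of its points and in suitable orthonormal coordinates, it is the graph of a convex function. The curvature may vanish. Our first main theorem settles the conjecture for such hypersurfaces.

\begin{thm}\label{Mthm1}
Let $n\geq2$ and let $\Sigma_1,\dots,\Sigma_n$ be transversal compact pieces of convex $C^2$ hypersurfaces in $\R^n$. Then {\upshape(\ref{conj})} holds, with $C$ depending only on the $\Sigma_j$.
\end{thm}

For the paraboloid this is a statement about the Schr\"odinger equation.

\begin{cor}
Let $X_1,\dots,X_{d+1}\subseteq\R^d$ be compact sets such that no affine hyperplane meets all of them. If $\hat g_j$ is supported in $X_j$, then
\[
\Big\|\prod_{j=1}^{d+1}e^{it\Delta}g_j\Big\|_{L^{2/d}(\R^{d+1})}\leq C(X_1,\dots,X_{d+1})\prod_{j=1}^{d+1}\|g_j\|_{L^2(\R^d)}.
\]
\end{cor}

We deduce Theorem \ref{Mthm1} from a stronger statement, suited to induction on the dimension.

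\begin{dfn}\upshape
Let $0<\tau\leq1\leq R$. A \emph{$(\tau,R)$-cap} is a compact set $\Sigma\subseteq\bar B(0,1/\tau)\subseteq\R^n$ together with a map $v:\Sigma\to\bar B(0,1)$ such that
\begin{align}\label{cap}
v(\xi)\cdot(\xi-\xi')\geq|v(\xi)-v(\xi')|^2-\frac1{\tau R}\quad\text{for all }\xi,\xi'\in\Sigma.
\end{align}
A \emph{$(\tau,R)$-system} is an $n$-tuple $\mathbf f=(f_1,\dots,f_n)$ of integrable functions on $\R^n$ with the following two properties.
\begin{enumerate}
\item Each $f_j$ is a countable sum $\sum_\alpha|u_{j,\alpha}|^2$, where $\hat u_{j,\alpha}$ is supported in a $(\tau,R)$-cap $(\Sigma_{j,\alpha},v_{j,\alpha})$. The values of the maps $v_{j,\alpha}$ are called the \emph{directions} of $f_j$.
\item If $v_j$ is a direction of $f_j$ for each $j$, then $|\det(v_1,\dots,v_n)|\geq\tau$.
\end{enumerate}
\end{dfn}

\begin{thm}\label{Mthm2}
For every $n\geq1$ and every $(\tau,R)$-system in $\R^n$ we have
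\[
\|f_1\cdots f_n\|_{L^{1/(n-1)}(\R^n)}\leq C(n,\tau)R^{-n}\prod_{j=1}^n\|f_j\|_{L^1(\R^n)},
\]
where the norm on the left is the $L^\infty$ norm if $n=1$.
\end{thm}

Let us compare this with earlier work. Guth's theorem improves the factor $R^\varepsilon$ to a power of $\log R$ (see Bennett \cite{bennett} and Zhang \cite{zhang}). Tao \cite{tao} proved the global estimate for all exponents larger than $2/(n-1)$. The Mizohata--Takeuchi conjecture offered a route to the endpoint, but Cairo \cite{cairo} disproved it. As far as we know, (\ref{conj}) was open even for the paraboloid in $\R^3$. The earlier estimates do not need convexity. We use it in one place, Lemma \ref{split}, and we do not settle (\ref{conj}) for saddle-shaped hypersurfaces (see Question \ref{q1}).

One step of our proof resembles the way Funano \cite{funano} applies Gromov's ham sandwich method. He cuts a convex domain into convex Voronoi cells, spends one free parameter on each cell to divide its measure as required, and converts this into an estimate by the $(1,1)$-Poincar\'e inequality. We spend the parameters on the Voronoi cells themselves, so that a ball is divided into convex cells of prescribed volumes. A minimization then takes the place of the Borsuk--Ulam theorem. The partition defines a convex function, which is Brenier's potential \cite{brenier}, and the Cheeger constant of the ball shows that this function is stable. We pair its Hessian with a positive and almost divergence-free tensor. This last idea is due to Serre \cite{serre}.

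Where the averaged Hessian is nearly round, we pass to a smaller scale with a summable loss, in the spirit of \cite{bht,bbbcf}. Where it is eccentric, we either gain a power of the scale or factor the problem through a subspace, as is done for Brascamp--Lieb inequalities in \cite{bcct}.

\section{Preliminaries}

We write $A\lesssim A'$ if $A\leq CA'$ with $C=C(n,\tau)$, and $A\sim A'$ if also $A'\lesssim A$. The closed unit ball is $B$. Unless stated otherwise, $n\geq2$ and $\mathbf f$ is a $(\tau,R)$-system with no $f_j$ equal to zero. All directions then have length at least $\tau$. We put $f:=f_1+\dots+f_n$.

\subsection{Caps and local averages}
Use (\ref{cap}) for both $(\xi,\xi')$ and $(\xi',\xi)$. This gives
\begin{align}\label{capreg}
|v(\xi)-v(\xi')|\lesssim|\xi-\xi'|+R^{-1/2},\qquad
|v(\xi)\cdot(\xi-\xi')|\lesssim|\xi-\xi'|^2+R^{-1}.
\end{align}

Let $\beta_r(x):=c_nr^{-n}(1+|x|/r)^{-n-2}$, normalized to have integral $1$, and put $\av F_r:=\beta_r*F$. We have
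\[
\beta_r(x+z)\leq(1+|z|/r)^{n+2}\beta_r(x),\qquad \beta_r*\beta_s\sim\beta_r\quad(0<s\leq r).
\]
For $r\geq1$ let $\cN_r=\cN_r(\mathbf f)$ be the least number such that
\[
r^{-n}\int_{B(y,r)}\prod_jf_j^{1/(n-1)}\leq\cN_r\prod_j\av{f_j}_r(y)^{1/(n-1)}\quad\text{for all }y.
\]
It does not change when the $f_j$ are multiplied by positive constants. Replacing $B(y,r)$ by $B(y,2r)$ or $B(y,r/4)$ changes it by a bounded factor. Since $\hat f_j$ is supported in $\bar B(0,2/\tau)$, we have $f_j\lesssim\av{f_j}_1$. Hence $\cN_r\lesssim1$ when $r\lesssim1$.

Let $\nu\geq0$ be a bounded function of compact support, regarded also as a measure. Set
\[
\Theta:=(\nu f_1\cdots f_n)^{1/n}.
\]
For $t\in\{r,2r\}$, H\"older's inequality gives
\begin{align}\label{holder}
r^{-n}\int_{B(y,t)}\Theta\lesssim\cN_r^{1-1/n}\Big(r^{-n}\nu(B(y,t))\prod_j\av{f_j}_r(y)\Big)^{1/n}.
\end{align}

There is a converse. Given $y$ and $r$, normalize the $f_j$ by $\av{f_j}_r(y)=1$. Let $\nu$ be the multiple of $1_{B(y,r/4)}\prod_jf_j^{1/(n-1)}$ of total mass $|B|$. We call this the \emph{extremal choice} at $(y,r)$; balls on which the product vanishes can be ignored. For this choice,
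\begin{align}\label{dual}
r^{-n}\int_{B(y,r/4)}\prod_jf_j^{1/(n-1)}\sim\Big(r^{1-n}\int\Theta\Big)^{n/(n-1)}.
\end{align}

\subsection{Convex functions and the Cheeger constant}
Let $\Omega$ be a bounded convex domain, $p$ a Lipschitz function on it, and $m_p$ a median of $p$. The Cheeger constant $h(\Omega)$ satisfies
\begin{align}\label{cheeger}
h(\Omega)\|p-m_p\|_{L^1(\Omega)}\leq\|\nabla p\|_{L^1(\Omega)},\qquad h(\Omega)\geq1/\diam\Omega
\end{align}
(see \cite[Section 2.2]{funano}).

Let $\varphi:\R^n\to\R$ be convex. Its Hessian $D^2\varphi$ is a measure with values in the positive semidefinite matrices. We write $\nabla^2\varphi$ for the density of its absolutely continuous part. The Monge--Amp\`ere measure of $\varphi$ is $X\mapsto|\partial\varphi(X)|$, where $\partial\varphi$ is the subdifferential. Its absolutely continuous part has density $\det\nabla^2\varphi$ (see \cite[Section 4]{mccann}). We say that $\varphi$ \emph{dominates} a measure $\mu$ if $|\partial\varphi(X)|\geq\mu(X)$ for all Borel sets $X$.

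\begin{lem}\label{lip}
If $\varphi$ is convex and $\ell$-Lipschitz on $B(y,r)$, then $\Delta\varphi(B(y,r))\lesssim\ell r^{n-1}$. Conversely, after subtraction of an affine function, any convex $\varphi$ has Lipschitz constant $\lesssim r^{1-n}\Delta\varphi(B(y,4r))$ on $B(y,r)$.
\end{lem}

\begin{proof}
The mean $m(t)$ of $\varphi$ over $\partial B(y,t)$ is convex in $t$, and $m'(t)=c\,t^{1-n}\Delta\varphi(B(y,t))$ for almost all $t$. The first statement follows.

For the second we may assume $\varphi\geq0=\varphi(y)$. Then $m(3r)\lesssim r^{2-n}\Delta\varphi(B(y,4r))$ by convexity of $m$. Subharmonicity gives $\sup_{B(y,2r)}\varphi\lesssim m(3r)$. The Lipschitz constant on $B(y,r)$ is at most $1/r$ times this supremum.
\end{proof}

\subsection{Energy tensors}
Fix a real even Schwartz function $k$ with $\|k\|_2=1$ and $\hat k$ supported in $B$. For $\lambda\geq1$ put
\[
k_{\lambda,\xi}(x):=(2\pi\lambda)^{-n/2}k(x/\lambda)e^{ix\cdot\xi},\qquad K_\lambda(x):=\lambda^{-n}k(x/\lambda)^2.
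\]
By Plancherel's theorem, every $u\in L^2$ satisfies
\begin{align}\label{planch}
\int|u*k_{\lambda,\xi}|^2\,d\xi=K_\lambda*|u|^2,\qquad u=\int u*k_{\lambda,\xi}*k_{\lambda,\xi}\,d\xi.
\end{align}

Put $F_{j,\alpha,\xi}:=\av{|u_{j,\alpha}*k_{\lambda,\xi}|^2}_\lambda$. This vanishes unless $\dist(\xi,\Sigma_{j,\alpha})\leq1/\lambda$. For such $\xi$ choose, measurably from a finite net, a point of $\Sigma_{j,\alpha}$ within $2/\lambda$ of $\xi$. Let $v_{j,\alpha,\xi}$ be the direction at that point. We define
\[
S_j^\lambda:=\sum_\alpha\int F_{j,\alpha,\xi}\;v_{j,\alpha,\xi}\otimes v_{j,\alpha,\xi}\,d\xi,\qquad S^\lambda:=\sum_jS_j^\lambda.
\]
These are smooth fields of positive semidefinite matrices. By (\ref{planch}) we have $\sum_\alpha\int F_{j,\alpha,\xi}\,d\xi\sim\av{f_j}_\lambda$, and so $\tr S^\lambda\sim\av f_\lambda$.

Write $S:H:=\tr(SH)$. If $H$ is positive semidefinite and $v_j$ is a direction of $f_j$, then Hadamard's inequality for the matrix $(Hv_i\cdot v_j)$ gives
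\begin{align}\label{had0}
\tau^2\det H\leq\prod_jHv_j\cdot v_j.
\end{align}
Integrating in each $v_j$ we obtain, at every point,
\begin{align}\label{had}
\Big(\det H\prod_j\av{f_j}_\lambda\Big)^{1/n}\lesssim S^\lambda:H.
\end{align}
For $r\geq\lambda$ the same holds with $\av{f_j}_r$ and $\av{S^\lambda}_r$.

\begin{lem}\label{piece}
Let $u\in L^2$, let $X\subseteq\R^n$ be bounded and measurable, and put $u^X:=\int_Xu*k_{\lambda,\xi}*k_{\lambda,\xi}\,d\xi$. Then for $r\geq\lambda$,
\[
\av{|u^X|^2}_r\lesssim\int_X\av{|u*k_{\lambda,\xi}|^2}_r\,d\xi.
\]
\end{lem}

\begin{proof}
Put $U(z,t):=\int_X(u*k_{\lambda,\xi})(z)e^{it\cdot\xi}d\xi$. The Cauchy--Schwarz inequality gives
\[
|u^X(x)|^2\lesssim\int|k((x-z)/\lambda)|\,|U(z,x-z)|^2dz.
\]
Multiply by $\beta_r(x-y)$ and use $\beta_r(x-y)|k((x-z)/\lambda)|\lesssim\beta_r(z-y)$. Then integrate in $x$ by Plancherel's theorem.
\end{proof}

A \emph{$(y,L)$-cutoff} is a smooth function $\chi$ supported in $B(y,10L)$ with $|\nabla^m\chi|\lesssim L^{-n-m}$ for $m=0,1,2$. The next lemma says that the energy tensors are almost divergence-free and almost independent of $\lambda$.

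\begin{lem}\label{weak}
Let $1\leq L\leq R$ and $L^{-1/2}\leq\delta\leq1$, and let $\chi$ be a $(y,L)$-cutoff. Let each of $S,S'$ have the form $S^\lambda$ or $\av{S^\lambda}_s$, with its own parameters $\sqrt L\leq\lambda\leq\delta L$ and $s\leq\delta L$. For continuous $\varphi$, with $D^2\varphi$ taken as a distribution,
\begin{align}\label{A}
\Big|\int\chi\,S:D^2\varphi\Big|\lesssim L^{-2}\av f_L(y)\sup_{B(y,10L)}|\varphi|.
\end{align}
If $\varphi$ is $\Lambda L$-Lipschitz on $B(y,11L)$, then
\begin{align}\label{Bb}
\Big|\int\chi\,(S-S'):D^2\varphi\Big|\lesssim\delta^{1/3}\Lambda\av f_L(y).
\end{align}
\end{lem}

\begin{proof}
The tensor $S$ is a superposition of terms $F\,v\otimes v$ with $F\geq0$. Each term contributes $\int\varphi\,\partial_v^2(\chi F)$ to the integral in (\ref{A}). By (\ref{capreg}), $\hat F$ is supported in a slab $\{\zeta:|v\cdot\zeta|\lesssim1/L\}$. So there are Schwartz functions $w_m$ on $\R$, depending only on $n$ and $\tau$, with
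\[
L^m\partial_v^mF(x)=\int F(x-tLv)\,w_m(t)\,dt\qquad(m=0,1,2).
\]
It follows that $\int_{B(y,10L)}|\partial_v^mF|\lesssim L^{n-m}\av F_L(y)$. Adding up the terms proves (\ref{A}).

Next let $\rho\leq L$, and let $M$ be a matrix field supported in $B(y,10L)$ with $|M|\leq1$ and $|\nabla M|\leq1/\rho$. We claim that
\begin{align}\label{test}
\Big|\int M:(S-S')\Big|\lesssim\frac{\delta L}\rho\,L^n\av f_L(y).
\end{align}
Let $J$ be $\beta_t$ or $K_t$ with $t\leq\delta L$. Then $|J*M-M|\lesssim(\delta L/\rho)L^n\beta_L(\cdot-y)$. On $B(y,20L)$ this follows from the first moment of $J$, and outside that ball from the decay of $J$. We may therefore insert or delete a bounded number of such convolutions in $S$ and $S'$, at a cost allowed by (\ref{test}).

Let $\lambda,\lambda'$ be the parameters of $S,S'$. Delete all the convolutions with kernels $\beta_t$. Then convolve the first tensor with $K_{\lambda'}$ and the second with $K_\lambda$. By (\ref{planch}) both take the form
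\[
\sum_{j,\alpha}\iint|u_{j,\alpha}*k_{\lambda,\xi}*k_{\lambda',\xi'}|^2\,v\otimes v\,d\xi\,d\xi',
\]
where $v$ is the direction attached to $\xi$ in the first tensor and to $\xi'$ in the second. The integrand vanishes unless $|\xi-\xi'|\leq2L^{-1/2}$. In that case (\ref{capreg}) shows that the two directions differ by $O(L^{-1/2})=O(\delta)$. This proves (\ref{test}).

Finally let $\varphi_\rho$ be a mollification of $\varphi$ at scale $\rho$. By (\ref{A}), replacing $\varphi$ by $\varphi_\rho$ in (\ref{Bb}) costs $O(\rho/L)\Lambda\av f_L(y)$. The field $\chi D^2\varphi_\rho$ is $O(L^{-n}\Lambda L/\rho)$ times a field $M$ as above. So the remaining integral is $O(\delta L^2/\rho^2)\Lambda\av f_L(y)$. Take $\rho=\delta^{1/3}L$.
\end{proof}

\section{Voronoi partitions with prescribed volumes}

For distinct points $x_1,\dots,x_l\in\R^n$ and $a\in\R^l$ put
\[
p_a(\zeta):=\max_i(x_i\cdot\zeta-a_i),\qquad\Omega_i:=\{\zeta\in B\mid p_a(\zeta)=x_i\cdot\zeta-a_i\}.
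\]
The cells $\Omega_i$ form a convex partition of $B$. It is the usual Voronoi partition when $a_i=|x_i|^2/2$. As in the ham sandwich theorem, one parameter for each cell is enough to control the measures of all cells. The following proposition is known (\cite{aha,brenier}); we recall its short proof.

For a continuous convex function $p$ on $B$, write $p^*(x):=\max_{\zeta\in B}(x\cdot\zeta-p(\zeta))$. This is a convex $1$-Lipschitz function on $\R^n$.

\begin{prop}\label{voronoi}
Let $\mu$ be a measure of mass $|B|$ supported in $\bar B(0,r)$. There is a convex $r$-Lipschitz function $p$ on $B$ such that $\nabla p$ pushes Lebesgue measure forward to $\mu$. Moreover $p^*$ dominates $\mu$.
\end{prop}

\begin{proof}
First let $\mu=\sum_im_i\delta_{x_i}$ with $m_i>0$. The function $a\mapsto\int_Bp_a+\sum_im_ia_i$ is unchanged when one constant is added to all $a_i$, and it is proper on $\{\min_ia_i=0\}$. So it has a minimum. Its partial derivatives are $m_i-|\Omega_i|$. Hence $|\Omega_i|=m_i$ at the minimum, and we take $p=p_a$.

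A general $\mu$ is a weak limit of such measures. After adding constants, a subsequence of the corresponding functions converges uniformly. By convexity their gradients converge almost everywhere, so the limit $p$ has the required property. The last statement holds because $\zeta\in\partial p^*(\nabla p(\zeta))$ for almost every $\zeta\in B$.
\end{proof}

We now show that spreading out the prescribed measure hardly changes the convex function. Stability estimates of this kind are due to Berman \cite{berman} and Delalande--M\'erigot \cite{dm}. The version we need follows directly from (\ref{cheeger}). Put
\[
\gamma:=\frac1{2n+2}.
\]

\begin{lem}\label{spread}
Let $\varphi$ be a convex function that dominates $\nu$ and is $\Lambda L$-Lipschitz on $B(y,25L)$. For $0<t\leq3L$ there is a convex $\Lambda L$-Lipschitz function $\psi$ on $\R^n$ such that, on $B(y,20L)$,
\[
|\psi-\varphi|\lesssim(t/L)^\gamma\Lambda L^2\quad\text{and}\quad\det\nabla^2\psi(x)\gtrsim t^{-n}\nu(B(x,t))\ \text{ a.e.}
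\]
\end{lem}

\begin{proof}
The case $\Lambda=0$ is trivial. Otherwise translate and rescale so that $B(y,25L)$ becomes the unit ball and $\varphi$ is $1$-Lipschitz there. The radius $t$ becomes $\delta:=t/(25L)$.

For $\zeta\in B$ put $p(\zeta):=\max_{x\in B}(x\cdot\zeta-\varphi(x))$. Let $\mu$ be the image of Lebesgue measure on $B$ under $\nabla p$. If $|x|<1$ and $\zeta\in\partial\varphi(x)$, then $\zeta\in B$ and $x$ attains the maximum defining $p(\zeta)$. Hence $p^*=\varphi$ on $B$, and $\mu\geq\nu$ in the interior of $B$.

Let $\mu'$ be the convolution of $\mu$ with the uniform probability measure on $B(0,\delta)$. Let $q$ be given by Proposition \ref{voronoi} for $\mu'$. As $q^*$ dominates $\mu'$, it satisfies the required bound on the determinant. It remains to show that $p-q$ is uniformly within $O(\delta^\gamma)$ of a constant, for then so is $p^*-q^*$.

The two functions
\[
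G(\zeta):=p^*(\nabla q)+p-\zeta\cdot\nabla q,\qquad G'(\zeta):=q^*(\nabla p)+q-\zeta\cdot\nabla p
\]
are nonnegative. Their sum is $(p^*-q^*)(\nabla q)-(p^*-q^*)(\nabla p)$. Since $p^*-q^*$ is $2$-Lipschitz,
\[
\int_BG\leq\int(p^*-q^*)\,d(\mu'-\mu)\leq2\delta|B|.
\]
If $\zeta\pm z\in B$, the definition of $p^*$ gives $G(\zeta)\geq z\cdot\nabla q(\zeta)-p(\zeta+z)+p(\zeta)$. By convexity of $p$ we get
\[
z\cdot(\nabla q-\nabla p)(\zeta)\leq G(\zeta)+p(\zeta+z)+p(\zeta-z)-2p(\zeta).
\]
Take $z=\pm\sqrt\delta\,e_i$ and integrate over $B(0,1-\sqrt\delta)$. The second difference telescopes on each line parallel to $e_i$, so its integral is $O(\delta)$. The remaining shell has volume $O(\sqrt\delta)$. Thus $\|\nabla(p-q)\|_{L^1(B)}\lesssim\sqrt\delta$.

By (\ref{cheeger}), $\|p-q-m\|_{L^1(B)}\lesssim\sqrt\delta$ for a median $m$ of $p-q$. The function $p-q-m$ is $3$-Lipschitz and has a zero, so
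\[
\|p-q-m\|_\infty^{n+1}\lesssim\|p-q-m\|_{L^1(B)}\lesssim\sqrt\delta.\qedhere
\]
\end{proof}

The next proposition combines local estimates into an estimate on a larger ball.

\begin{prop}\label{sum}
Let $1\leq L\leq R$ and $\lambda:=L^{2/3}$, and let $\varphi$ be as in Lemma \ref{spread}. Let $\chi\geq0$ be a $(y,L)$-cutoff supported in $\bar B(y,2L)$. Suppose that $\tilde{\mathbf f}$ is a $(\tau,R)$-system with $\av{\tilde f_j}_\lambda\lesssim\av{f_j}_\lambda$ for all $j$, and put $\tilde\Theta:=(\nu\tilde f_1\cdots\tilde f_n)^{1/n}$. Then
\[
\int\chi\,\tilde\Theta\lesssim\cN_\lambda(\tilde{\mathbf f})^{1-1/n}\Big(\int\chi\,S^\lambda:D^2\varphi+L^{-\gamma/3}\Lambda\av f_L(y)\Big),
\]
where $S^\lambda$ is the tensor of $\mathbf f$.
\end{prop}

\begin{proof}
Take $\psi$ from Lemma \ref{spread} with $t=\lambda$. By (\ref{holder}) and (\ref{had}), for almost every $x\in B(y,10L)$,
\[
\lambda^{-n}\int_{B(x,\lambda)}\tilde\Theta\lesssim\cN_\lambda(\tilde{\mathbf f})^{1-1/n}\,S^\lambda(x):\nabla^2\psi(x).
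\]
Let $\chi'\geq0$ be a $(y,L)$-cutoff equal to $L^{-n}$ on $B(y,3L)$. For a suitable constant $C$, the function $\chi^+:=\chi+C(\lambda/L)\chi'$ satisfies $\chi^+(x)\geq\sup_{B(x,\lambda)}\chi$. Integrating the last display against $\chi^+$ gives
\[
\int\chi\,\tilde\Theta\lesssim\cN_\lambda(\tilde{\mathbf f})^{1-1/n}\int\chi^+S^\lambda:D^2\psi.
\]
Apply (\ref{A}) to $\psi-\varphi$ in order to replace $\psi$ by $\varphi$. Apply it to $\varphi-\varphi(y)$ and $\chi'$ in order to replace $\chi^+$ by $\chi$. Since $\lambda/L=L^{-1/3}$, both errors are $\lesssim L^{-\gamma/3}\Lambda\av f_L(y)$.
\end{proof}

This already gives the known logarithmic bound, now for systems.

\begin{cor}\label{log}
For $1\leq L\leq R$ we have $\cN_L\lesssim\cN_{L^{2/3}}$. Consequently $\cN_L\lesssim(\log(2+L))^{C(n,\tau)}$.
\end{cor}

\begin{proof}
Make the extremal choice at $(y,L)$. Proposition \ref{voronoi} provides a convex $1$-Lipschitz $\varphi$ dominating $\nu$. Use Proposition \ref{sum} with $\tilde{\mathbf f}=\mathbf f$, $\Lambda=1/L$ and $\chi=L^{-n}$ on $B(y,L)$. Together with (\ref{A}) it gives $L^{1-n}\int\Theta\lesssim\cN_{L^{2/3}}^{1-1/n}$. The first statement now follows from (\ref{dual}), and the second by iteration.
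\end{proof}

\section{Proof of main theorems}

We prove Theorem \ref{Mthm2} by induction on $n$. Let $n=1$. By (\ref{cap}), two points of a cap at which $v$ has the same sign are within $1/(\tau^2R)$ of each other. So a cap has measure $\lesssim1/R$, and $\|u_{1,\alpha}\|_\infty^2\lesssim R^{-1}\|u_{1,\alpha}\|_2^2$. Summing over $\alpha$ gives the theorem.

From now on $n\geq2$, and we assume Theorem \ref{Mthm2} in all lower dimensions and for all $\tau$. We first treat systems that are aligned with a subspace.

\begin{lem}\label{split}
Let $1\leq d\leq n-1$ and $1\leq r\leq R$, and let $W$ be a subspace of dimension $n-d$. If $n-d$ of the functions $f_j$ have all their directions within $1/r$ of $W$, then $\cN_r\lesssim1$.
\end{lem}

\begin{proof}
We may assume that these functions are $f_{d+1},\dots,f_n$ and that $r$ is large. Let $P$ and $Q$ be the orthogonal projections onto $W^\perp$ and $W$, and write $x=(z,w)\in W^\perp\times W$. For directions $v_j$ of $f_j$ we have
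\[
\tau\leq|\det(Pv_1,\dots,Pv_d)|\,|\det(Qv_{d+1},\dots,Qv_n)|+O(1/r).
\]
Both determinants are at most $1$ in absolute value, so both are at least $\tau/2$.

Fix a Schwartz function $\vartheta$ with $|\vartheta|\geq1$ on $B$ and $\hat\vartheta$ supported in $B$. Given $y$, multiply every $u_{j,\alpha}$ by $\vartheta((x-y)/r)$. Each cap is replaced by its closed $1/r$-neighborhood, to which we extend $v$ by choosing nearest points. We obtain a $(\tau/3,r)$-system $\tilde{\mathbf f}$ with
\[
\tilde f_j\geq f_j\text{ on }B(y,r),\qquad\|\tilde f_j\|_1\lesssim r^n\av{f_j}_r(y).
\]
Put $e_j(z):=\int_W\tilde f_j(z,w)\,dw$. Below, $u$ is a component of $\tilde f_j$ with cap $(\Sigma,v)$, and $\tau'>0$ depends only on $n$ and $\tau$.

Let $j>d$. The Fourier transform of $u(z,\cdot)$ is supported in $Q\Sigma$. Since $|Pv|\leq1/r$, for $\xi,\xi'\in\Sigma$ we have
\begin{align}\label{shadow}
Qv(\xi)\cdot(Q\xi-Q\xi')\geq|Qv(\xi)-Qv(\xi')|^2-O(1/r).
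\end{align}
Choose a preimage in $\Sigma$ of each point of $Q\Sigma$. By (\ref{shadow}) this makes $Q\Sigma$ a $(\tau',r)$-cap with directions $Qv$. Thus $(\tilde f_j(z,\cdot))_{j>d}$ is a $(\tau',r)$-system in $W$ for almost every $z$. We apply Theorem \ref{Mthm2} in $W$, and then H\"older's inequality with $n-1=d+(n-d-1)$. This gives
\begin{align}\label{leaf}
\Big\|\prod_{j=1}^n\tilde f_j(z,\cdot)\Big\|_{L^{1/(n-1)}(W)}\lesssim r^{-(n-d)}\prod_{j=1}^ne_j(z).
\end{align}

Let $j\leq d$. Partition $W$ into cubes $I$ of side $1/r$. Expand the partial Fourier transform of $u$ in $w$ in orthonormal bases of the spaces $L^2(I)$. By Plancherel's theorem,
\[
\int_W|u(z,w)|^2dw=\sum_{I,m}|u_{I,m}(z)|^2,
\]
where $\hat u_{I,m}$ is supported in $P(\Sigma\cap Q^{-1}\bar I)$. On $\Sigma\cap Q^{-1}\bar I$ we have $|Q\xi-Q\xi'|\lesssim1/r$, so (\ref{shadow}) holds there with $P$ in place of $Q$. Hence $(e_1,\dots,e_d)$ is a $(\tau',r)$-system in $W^\perp$.

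Take the $L^{1/(n-1)}$ norm of (\ref{leaf}) in $z$. H\"older's inequality with $n-1=(d-1)+(n-d)$ and Theorem \ref{Mthm2} in $W^\perp$ yield
\[
\|\tilde f_1\cdots\tilde f_n\|_{L^{1/(n-1)}(\R^n)}\lesssim r^{-n}\prod_j\|\tilde f_j\|_1\lesssim r^{n(n-1)}\prod_j\av{f_j}_r(y).
\]
This says that $\cN_r\lesssim1$.
\end{proof}

We now set up the induction on scales. Put
\[
\kappa:=\gamma/3,\qquad a:=\kappa/4,\qquad\eta:=a\gamma/2,\qquad\varepsilon:=\eta/(4n^2).
\]
Let $L_*=L_*(n,\tau)$ be large, in particular $L_*^a\geq100$, and assume $R>L_*$. Define $L_0:=R$ and $L_{i+1}:=L_i^{1-a}$, up to the first index $N$ with $L_N\leq L_*$. Put $\lambda_i:=L_i^{2/3}$.

Let $b$ be a smooth even probability density, supported in $B$ and positive on $\bar B(0,1/2)$. Set
\[
b_L:=L^{-n}b(\cdot/L),\qquad\chi_i:=b_{L_i}*b_{L_{i+1}}*\dots*b_{L_N}.
\]
Then $\chi_i$ is a $(0,L_i)$-cutoff supported in $B(0,2L_i)$. For $i<N$, the function $(L_i/L_{i+1})(\chi_i-b_{L_i})$ is also a $(0,L_i)$-cutoff.

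Fix $\nu$ and a convex function $\varphi$ dominating it. A positive semidefinite matrix $H$ is \emph{admissible at $(i,y)$} if
\[
\det H\geq L_i^{-n}\nu(B(y,2L_i))\quad\text{and}\quad\tr H\geq L_i^{-n}\Delta\varphi(B(y,100L_i)).
\]
For such $H$ we consider the following sum of three nonnegative terms:
\begin{align*}
\cE_i(y,H):={}&\int\chi_i(\cdot-y)\,S^{\lambda_i}:D^2\varphi\\
&+L_i^{-\varepsilon}\av{S^{\lambda_i}}_{L_i}(y):H+L_i^{-\kappa}\av f_{L_i}(y)\tr H.
\end{align*}

\begin{prop}\label{key}
If $0\leq i\leq N$ and $H$ is admissible at $(i,y)$, then $\chi_i*\Theta(y)\lesssim\cE_i(y,H)$.
\end{prop}

\begin{proof}
Let $A_i$ be the least constant such that $\chi_i*\Theta(y)\leq A_i\cE_i(y,H)$ for all $y$ and all admissible $H$. Since $L_N\lesssim1$, the inequalities (\ref{holder}) and (\ref{had}) bound $\chi_N*\Theta(y)$ by a constant times the second term of $\cE_N$. So $A_N\lesssim1$. We shall prove
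\begin{align}\label{rec}
A_i\leq\max\{C,(1+CL_{i+1}^{-\varepsilon})A_{i+1}\}\qquad(i<N)
\end{align}
with $C=C(n,\tau)$. As $\sum_iL_i^{-\varepsilon}\lesssim1$, this implies the proposition.

Fix $i$, $y$ and $H$. We write $L,\lambda$ for $L_i,\lambda_i$ and $L',\lambda'$ for $L_{i+1},\lambda_{i+1}$. Put $\delta:=L'/L=L^{-a}$, so that $\sqrt L\leq\lambda'\leq\lambda\leq\delta L$. We also abbreviate
\[
T:=\int\chi_i(\cdot-y)S^\lambda:D^2\varphi,\quad Y:=\av{S^\lambda}_L(y):H,\quad Z:=\av f_L(y)\tr H.
\]
Thus $\cE_i(y,H)=T+L^{-\varepsilon}Y+L^{-\kappa}Z$. Subtracting an affine function from $\varphi$ affects neither these quantities nor domination. By Lemma \ref{lip} we may therefore assume that $\varphi$ is $\Lambda L$-Lipschitz on $B(y,25L)$ with $\Lambda\lesssim\tr H$. Let $s_1\geq\dots\geq s_n$ be the eigenvalues of $H$.

\medskip
\noindent\textbf{Case 1:} $s_n\geq L^{-\eta}\tr H$. Since $\tr\av{S^\lambda}_L\sim\av f_L$, we have
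\begin{align}\label{ZY}
Z\lesssim L^\eta Y.
\end{align}
Take $\psi$ from Lemma \ref{spread} with $t=3L'$. Let $\Phi(x)$ be the average of $(\varphi+\psi)/2$ over $B(x,100L')$. For $x\in B(y,L)$ put
\[
H'(x):=C_1\frac{D^2(\varphi+\psi)(B(x,100L'))}{2|B(x,100L')|},
\]
so that $H'=C_1D^2\Phi$.

Almost everywhere on $B(x,L')$ we have $\det\nabla^2\psi\gtrsim L'^{-n}\nu(B(x,2L'))$. The function $\det^{1/n}$ is concave and monotone on positive semidefinite matrices. Hence $H'(x)$ is admissible at $(i+1,x)$ if $C_1=C_1(n)$ is large enough. Lemmas \ref{lip} and \ref{spread} also give
\[
\tr H'(x)\lesssim\delta^{-1}\tr H,\qquad\sup_{B(y,10L)}|\Phi-\varphi|\lesssim\delta^\gamma L^2\tr H.
\]
Because $\chi_i=b_L*\chi_{i+1}$, we get
\begin{align}\label{down}
\chi_i*\Theta(y)\leq A_{i+1}\int b_L(x-y)\,\cE_{i+1}(x,H'(x))\,dx.
\end{align}

We integrate the three terms of $\cE_{i+1}$ separately. By (\ref{Bb}) the first term gives
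\[
\int\chi_i(\cdot-y)S^{\lambda'}:D^2\varphi\leq T+O(\delta^{1/3})Z.
\]
The second term gives
\[
C_1L'^{-\varepsilon}\int b_L(\cdot-y)\av{S^{\lambda'}}_{L'}:D^2\Phi\leq C_1L'^{-\varepsilon}\big(T+O(\delta^\gamma)Z\big).
\]
Here we replaced $\Phi$ by $\varphi$ and then $b_L$ by $\chi_i$, both by (\ref{A}), and finally $\av{S^{\lambda'}}_{L'}$ by $S^\lambda$, by (\ref{Bb}). The three errors are $O(\delta^\gamma)Z$, $O(\delta)Z$ and $O(\delta^{1/3})Z$. Since $b_L*\beta_{L'}\lesssim\beta_L$, the third term gives $O(L'^{-\kappa}\delta^{-1})Z$. Note that $L'^{-\kappa}\delta^{-1}\leq L^{-\kappa/2}\leq\delta^\gamma$.

We have $\delta^\gamma=L^{-2\eta}$. By (\ref{ZY}), the errors add up to $O(L^{-\eta})Y$, which is at most $L^{-\varepsilon}Y$ if $L_*$ is large. So (\ref{down}) yields
\[
\chi_i*\Theta(y)\leq(1+C_1L'^{-\varepsilon})A_{i+1}\,\cE_i(y,H).
\]

\medskip
\noindent\textbf{Case 2:} $s_n<L^{-\eta}\tr H$. Put $\Gamma:=L^{\eta/n}=L^{4n\varepsilon}$ and $\theta:=L^{-\varepsilon}$. For large $L_*$ we have $\Gamma\geq n$, and so $s_n<\Gamma^{1-n}s_1$. Hence $s_{d+1}<s_d/\Gamma$ for some $1\leq d\leq n-1$. Let $W$ be spanned by the eigenvectors belonging to $s_{d+1},\dots,s_n$.

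Using the second identity in (\ref{planch}), write $u_{j,\alpha}=u'_{j,\alpha}+u''_{j,\alpha}$. Here $u'_{j,\alpha}$ is the integral over those $\xi$ with $\dist(v_{j,\alpha,\xi},W)\leq\theta$. Put
\[
f_j':=\sum_\alpha|u'_{j,\alpha}|^2,\qquad f_j'':=\sum_\alpha|u''_{j,\alpha}|^2.
\]
Both pieces of $u_{j,\alpha}$ have Fourier support in $\Sigma_{j,\alpha}$, and we take these supports as their caps. By (\ref{capreg}), all directions of $f_j'$ are then within $\theta+O(L^{-1/2})\leq2\theta$ of $W$.

For $J\subseteq\{1,\dots,n\}$ let $\mathbf f^J$ be the system with $f_j^J=f_j''$ for $j\in J$ and $f_j^J=f_j'$ otherwise. Put $\Theta^J:=(\nu f_1^J\cdots f_n^J)^{1/n}$. Then $\Theta\lesssim\sum_J\Theta^J$, and we may ignore those $J$ for which some $f_j^J$ is zero. Lemma \ref{piece} gives $\av{f_j^J}_\lambda\lesssim\av{f_j}_\lambda$.

Suppose that $|J|\leq d$. A bounded number of applications of Corollary \ref{log} gives $\cN_\lambda(\mathbf f^J)\lesssim\cN_r(\mathbf f^J)$ for some $1\leq r\leq L^{\varepsilon/2}\leq1/(2\theta)$. Thus $\cN_\lambda(\mathbf f^J)\lesssim1$ by Lemma \ref{split}. Proposition \ref{sum} now shows that
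\[
\chi_i*\Theta^J(y)\lesssim T+L^{-\kappa}Z.
\]

Suppose that $|J|\geq d+1$. Let $H_\Gamma\leq H$ be obtained from $H$ by dividing $s_1,\dots,s_d$ by $\Gamma$. If $|v|\leq1$ and $\dist(v,W)>\theta$, then $Hv\cdot v\geq\theta^2s_d$, and so
\[
H_\Gamma v\cdot v\leq\Gamma^{-1}Hv\cdot v+s_{d+1}\leq2\Gamma^{-1}\theta^{-2}Hv\cdot v.
\]
Let $v_j$ be directions of $f_j$ with $\dist(v_j,W)>\theta$ for $j\in J$. Apply (\ref{had0}) to $H_\Gamma$, whose determinant is $\Gamma^{-d}\det H$, and use the last inequality for $d+1$ indices in $J$. We obtain
\[
\det H\lesssim\Gamma^{-1}\theta^{-2n}\prod_jHv_j\cdot v_j=L^{-2n\varepsilon}\prod_jHv_j\cdot v_j.
\]
Take $v_j=v_{j,\alpha,\xi}$ and integrate with the weight $\av{F_{j,\alpha,\xi}}_L(y)$ over the pairs $(\alpha,\xi)$ used in the definition of $f_j^J$. By Lemma \ref{piece} with $r=L$,
\[
\det H\prod_j\av{f_j^J}_L(y)\lesssim L^{-2n\varepsilon}Y^n.
\]
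Now (\ref{holder}), the admissibility of $H$ and Corollary \ref{log} give
\[
\chi_i*\Theta^J(y)\lesssim(\log L)^{C}L^{-2\varepsilon}Y\lesssim L^{-\varepsilon}Y.
\]

Summing over $J$, we find $\chi_i*\Theta(y)\lesssim\cE_i(y,H)$ in Case 2, with a constant that does not involve $A_{i+1}$. The two cases prove (\ref{rec}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Mthm2}]
We first show that $\cN_R\lesssim1$, for which we may assume $R>L_*$. Make the extremal choice at $(y,R)$. Take a convex $1$-Lipschitz $\varphi$ dominating $\nu$ from Proposition \ref{voronoi}. By Lemma \ref{lip}, the matrix $H=CR^{-1}\mathrm{Id}$ is admissible at $(0,y)$ for a suitable $C=C(n)$. By (\ref{A}) we have $\cE_0(y,H)\lesssim R^{-1}$.

Since $\chi_0\gtrsim R^{-n}$ on $B(0,R/4)$, Proposition \ref{key} gives $R^{1-n}\int\Theta\lesssim1$. As $y$ is arbitrary, (\ref{dual}) shows that $\cN_R\lesssim1$.

Integrate the inequality defining $\cN_R$ in $y$. The inequalities of H\"older and Young then give
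\[
\|f_1\cdots f_n\|_{1/(n-1)}\lesssim\prod_j\|\av{f_j}_R\|_{n/(n-1)}\leq\prod_j\|\beta_R\|_{n/(n-1)}\|f_j\|_1.
\]
Since $\|\beta_R\|_{n/(n-1)}\sim R^{-1}$, the induction on $n$ is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Mthm1}]
In this proof constants may depend on the $\Sigma_j$. We cut each hypersurface into finitely many pieces. So we may assume that $\Sigma_j$, in its own coordinates, lies in the graph over $\bar B(t_0,\rho)\subseteq\R^{n-1}$ of a function $h$ with $0\leq D^2h\leq\ell\,\mathrm{Id}$ on $B(t_0,4\rho)$, where $\ell>0$.

For $t,t'\in\bar B(t_0,\rho)$ put $h_t(s):=h(s)-h(t)-\nabla h(t)\cdot(s-t)$. This function is nonnegative. Taylor's formula at $t'$, evaluated at the point $t'-\nabla h_t(t')/\ell\in B(t_0,4\rho)$, therefore gives
\[
h_t(t')\geq\frac1{2\ell}|\nabla h(t)-\nabla h(t')|^2.
\]
For $\xi=(t,h(t))$ define $v(\xi):=c(\nabla h(t),-1)$, with $0<c\leq1/(2\ell)$ so small that $|v|\leq1$. If $\xi'=(t',h(t'))$, then
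\[
v(\xi)\cdot(\xi-\xi')=c\,h_t(t')\geq|v(\xi)-v(\xi')|^2.
\]
Hence the closed $1/R$-neighborhood of $\Sigma_j$ is a $(\tau,R)$-cap, with $\tau$ independent of $R\geq1$. Its directions are normals of $\Sigma_j$ of length at least $c$.

Let $\vartheta$ be as in the proof of Lemma \ref{split} and put $u_j:=\vartheta(\cdot/R)E_jg_j$. By transversality and compactness, $(|u_1|^2,\dots,|u_n|^2)$ is a $(\tau,R)$-system, after decreasing $\tau$ if necessary. Plancherel's theorem on the hyperplanes parallel to the base of the graph gives $\|u_j\|_2^2\leq CR\|g_j\|_2^2$. By Theorem \ref{Mthm2},
\[
\Big\|\prod_jE_jg_j\Big\|^2_{L^{2/(n-1)}(B(0,R))}\leq CR^{-n}\prod_j\|u_j\|_2^2\leq C'\prod_j\|g_j\|_2^2.
\]
Letting $R\to\infty$ finishes the proof.
\end{proof}

\section{Questions}

We end with three problems left open by our argument.

\begin{quest}\label{q1}
Does {\upshape(\ref{conj})} hold for all transversal $C^2$ hypersurfaces?
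\end{quest}

For $n\geq2$, outside Lemma \ref{split} we used (\ref{cap}) only through (\ref{capreg}), which holds near any $C^2$ hypersurface. So it would be enough to prove Lemma \ref{split} under (\ref{capreg}) alone. The difficulty lies in (\ref{shadow}). The outline of the shadow of a convex body is again a convex hypersurface, whereas the outline of a general hypersurface may have cusps and many sheets.

\begin{quest}
Can the factor $R^\varepsilon$ be removed from the restriction estimates of Brascamp--Lieb type in \cite{bbfl}, where the submanifolds have arbitrary codimension?
\end{quest}

For a normal space $V$ of higher dimension, a natural substitute for $Hv\cdot v$ is the determinant of the quadratic form $H$ restricted to $V$.

\begin{quest}
What is the best dependence on $\tau$ of the constant in Theorem \ref{Mthm2}?
\end{quest}

\end{document}
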